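\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bo}{\mathbf 0}
\newcommand{\HP}{\mathcal H_{\mathcal P}}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Finite Lipschitz Covers of Critical, Nodal and Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical set of a solution to an elliptic equation with Lipschitz coefficients lies in finitely many Lipschitz graphs of codimension two, and that the nodal set of a solution to a parabolic inequality lies in finitely many regular parabolic Lipschitz graphs. No exceptional set is removed, and the number of graphs is bounded in terms of a doubling constant. For the parabolic singular set, $K$ regular graphs cover all but a set of measure $O(K^{-\gamma})$ for each $\gamma<1$. This fails for $\gamma>1$, even for the heat equation. If doubling is assumed at all small scales, these results hold for Dini coefficients. If the coefficients are smooth, finitely many Euclidean Lipschitz graphs cover the whole parabolic singular set.
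\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $\bx=(x,t)\in\R^n\times\R$, set $|\bx|=\max\{|x|,|t|^{1/2}\}$ and
\[
P(\bx,r)=B(x,r)\times(t-r^2,t+r^2),\qquad Q(\bx,r)=B(x,r)\times(t-r^2,t],\qquad P_r=P(\bo,r).
\]
We consider weak solutions on $P_5$ of
\begin{equation}\label{eq:pde}
\begin{gathered}
|\partial_tu-\Div(a\nabla u)|\le M(|u|+|\nabla u|),\\
(1+M)^{-1}I\le a=a^T\le(1+M)I,\qquad |a(\bx)-a(\by)|\le\omega(|\bx-\by|).
\end{gathered}
\end{equation}
Here $\omega$ is concave and nondecreasing with $\int_0^1\omega(r)\,dr/r<\infty$. The Lipschitz case is $\omega(r)=Mr$, and the elliptic case is that of time-independent $u$ and $a$. The objects of interest are the nodal set $Z(u)=\{u=0\}$, the singular set $S(u)=\{u=|\nabla u|=0\}$ and, in the elliptic case, the critical set $\{\nabla u=0\}$.

The known structure theorems cover these sets by countably many graphs, often after a null set has been discarded. We ask when a bounded number of graphs suffices, as it does for algebraic sets of bounded degree. The answers are stated in Section~\ref{sec:main}, and the method is described in Section~\ref{sec:outline}.

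\subsection{Background}
If $u$ is real analytic, all three sets are locally finite unions of pieces of Lipschitz graphs, by subanalytic geometry \cite{Ku}. This theory is lost as soon as the coefficients are merely smooth. The singular set of an elliptic equation in $\R^3$ may then contain infinitely many loops accumulating at a point (Example~\ref{ex:C1}).

For elliptic equations, the dimension bound $n-2$ for $S(u)$ goes back to \cite{CF,HS}. Han \cite{Han} showed that $S(u)$ lies in countably many $C^1$ submanifolds. For smooth coefficients, local finiteness of the $(n-2)$-dimensional measure was proved in \cite{HHL,HHHN}. Following \cite{CNV}, Naber and Valtorta \cite{NV} obtained Minkowski estimates of the right dimension for Lipschitz coefficients. Under a doubling assumption, these were extended to H\"older coefficients by Huang and Jiang \cite{HJ1}, and to Dini coefficients by Jiang and Wang \cite{JW}. For harmonic functions, the sharp dependence of the measure on the frequency has recently been found \cite{SZ,Sharp}.

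For parabolic equations, the size of the nodal set was estimated by Han and Lin \cite{HL}, and on each time slice by Huang and Jiang \cite{HJ2}. Our starting point is the work of Hallgren, Koirala and Ma \cite{HKM} on the Lipschitz case of \eqref{eq:pde}. They proved parabolic Minkowski estimates for $Z(u)$ and $S(u)$. They also covered both sets, up to null sets, by countably many regular parabolic Lipschitz graphs with small constants and summable sizes. Regular graphs are the natural class here, since they are the Lipschitz graphs above which the $L^p$ Dirichlet problem for the heat equation is solvable for some $p$ \cite{BHMN}. A general theory of such countable covers has been announced by Koirala \cite{Ko}.

Volume bounds and countable covers say little about how the pieces are arranged. For instance, the boundary of the $k$-th generation of the four-corner Cantor set satisfies both kinds of estimate uniformly in $k$. Yet the number of $L$-Lipschitz graphs needed to cover half of it tends to infinity with $k$, for every $L$. A cover by boundedly many graphs excludes such behavior and implies the volume bounds.

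Finite covers have been obtained for the top singular stratum of mean curvature flows with cylindrical singularities \cite{CM}, and by Sobolev graphs for zero sets of smooth functions of finite vanishing order \cite{BBH}. Neither argument applies here. We have many different models, nested inside each other, and for Lipschitz coefficients $u$ need not be $C^2$.

\subsection{Main results}\label{sec:main}

\subsubsection{Elliptic setting}
An \emph{$L$-Lipschitz graph of dimension $k$} in Euclidean space is the graph of an $L$-Lipschitz map from a $k$-plane to its orthogonal complement. Throughout, $\Lambda\ge2$.

\begin{theorem}\label{thm:elliptic}
Let $n\ge2$, and let $u$ be a solution of \eqref{eq:pde} with $u$ and $a$ independent of time. Let $E=S(u)\cap B(0,\frac14)$. If $|\Div(a\nabla u)|\le M|\nabla u|$, we may instead take $E=\{\nabla u=0\}\cap B(0,\frac14)$. Assume that
\begin{equation}\label{eq:elldoubling}
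0<\int_{B(x,2r)}|u-u(x)|^2\le\Lambda\int_{B(x,r)}|u-u(x)|^2\qquad\text{for }x\in E,\ 0<r\le\Lambda^{-1}.
\end{equation}
Then $E$ is contained in the union of $N$ $L$-Lipschitz graphs of dimension $n-2$, where $N$ and $L$ depend only on $n,M,\omega,\Lambda$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The $r$-neighborhood of $E$ therefore has volume at most $Cr^2$ for $r\le1$, which is the estimate of \cite{NV,HJ1,JW} without their explicit constants. For $n=3$, the set $E$ lies on a curve of bounded length.
\item Even for smooth coefficients, the graphs cannot be taken to be $C^1$, or to have $L<1$ (Example~\ref{ex:C1}).
\item We obtain $N$ and $L$ by compactness, and make no claim about their growth in $\Lambda$.
\end{enumerate}
\end{remark}

\subsubsection{Parabolic setting}
Here we assume
\begin{equation}\label{eq:doubling}
0<\int_{Q(\bx,2r)}u^2\le\Lambda\int_{Q(\bx,r)}u^2\qquad\text{for }\bx\in P_{1/2},\ 0<r\le\Lambda^{-1}.
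\end{equation}
In the Lipschitz case, \cite[Theorems 2 and 3]{EFV} show that \eqref{eq:doubling} holds with $\Lambda=\Lambda(n,M,\Theta)$ as soon as
\[
\Theta=\sup_{|t|\le2}\frac{\int_{B(0,5)\times[-25,t]}u^2}{\int_{B(0,1/2)}u^2(x,t)\,dx}<\infty,
\]
which is the hypothesis of \cite{HKM}. Applying this to $u$ minus a constant, one sees that for Lipschitz coefficients \eqref{eq:elldoubling} also follows from a bound at a single scale. For the critical set it suffices to bound $\int_{B(0,5)}|\nabla u|^2/\int_{B(0,1/4)}|\nabla u|^2$, by the Poincar\'e and Caccioppoli inequalities.

\begin{definition}
Let $W\subset\R^n$ be a subspace of dimension $q$, and let $V=W^\perp\times\R$. Let $F\colon V\to W$ be compactly supported and $L$-Lipschitz for the parabolic distance. Suppose that
\[
\partial_t^{1/2}F(v,t)=c\int_\R\frac{F(v,t+\tau)-F(v,t)}{|\tau|^{3/2}}\,d\tau,
\]
with the usual normalizing constant $c$, has mean oscillation at most $L$ on every parabolic ball of $V$. Any translate of $\{(v+F(v,t),t):(v,t)\in V\}$ is then called an \emph{$L$-regular graph of codimension $q$}.
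\end{definition}

In the next three statements, $u$ satisfies \eqref{eq:pde} and \eqref{eq:doubling}, and the constants depend only on $n,M,\omega,\Lambda$ and on any subscript. We write $\HP^k$ for parabolic Hausdorff measure.

\begin{theorem}\label{thm:nodal}
The set $Z(u)\cap P_{1/4}$ is contained in the union of $N$ $L$-regular graphs $G_1,\dots,G_N$ of codimension one.
\end{theorem}

This gives the Minkowski estimate of \cite{HKM} for $Z(u)$ and, by slicing, the bound of \cite{HJ2} at every time. It also gives parabolic uniform rectifiability in the following strong local form.

\begin{corollary}\label{cor:UR}
If $\bx\in Z(u)$ and $P(\bx,r)\subset P_{1/4}$, then for some $i$,
\[
cr^{n+1}\le\HP^{n+1}\big(Z(u)\cap G_i\cap Q(\bx,r)\big)\le\HP^{n+1}\big(Z(u)\cap P(\bx,r)\big)\le Cr^{n+1}.
\]
\end{corollary}

The direct analogue of Theorem~\ref{thm:nodal} for $S(u)$ is false. We determine the exponent that governs the failure.

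\begin{theorem}\label{thm:singular}
Let $n\ge2$. For every $\gamma\in(0,1)$, every integer $K\ge1$ and every ball $P(\bx,r)\subset P_{1/4}$, there are $L$-regular graphs $G_1,\dots,G_K$ of codimension two such that
\[
\HP^n\Big(\big(S(u)\cap P(\bx,r)\big)\setminus\bigcup_{i=1}^KG_i\Big)\le C_\gamma K^{-\gamma}r^n.
\]
For $\gamma>1$ this fails with any choice of $L$, already for cubic solutions of the heat equation with $n=2$.
\end{theorem}

\subsubsection{Smooth setting}
For smooth coefficients, a finite cover of $S(u)$ exists once the graphs are allowed to tilt in the time direction.

\begin{theorem}\label{thm:smooth}
Let $u$ satisfy \eqref{eq:pde} and \eqref{eq:doubling}. Suppose that $\partial_tu=\Div(a\nabla u)+b\cdot\nabla u+b_0u$, where $a,b,b_0$ have $C^k$ norms at most $M_k$ for every $k$. Then $S(u)\cap P_{1/4}$ is contained in $N$ Euclidean $L$-Lipschitz graphs of dimension $n-1$ in $\R^{n+1}$, where $N$ and $L$ depend only on $n,M,\Lambda$ and $(M_k)$. In particular, its Euclidean $\mathcal H^{n-1}$ measure is bounded.
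\end{theorem}

For the heat equation with a bounded drift, this measure can be infinite (Example~\ref{ex:weierstrass}).

\subsection{Outline of the proof}\label{sec:outline}
A set lies on a Lipschitz graph when it misses a fixed cone placed at each of its points. Martikainen and Orponen \cite{MO} showed that a subset of an Ahlfors regular set has a big piece in a Lipschitz graph if each such cone meets it at boundedly many dyadic scales. In Lemma~\ref{lem:cover} we adapt the coding argument of Jones \cite{Jo} to show that this hypothesis covers the \emph{whole} set by boundedly many graphs. The hypothesis is checked at one point at a time, and no neck decomposition is needed.

At a fixed point and at each scale, $u$ is close to a caloric polynomial. The degree of the largest homogeneous part of this polynomial is monotone in the scale, and that part hardly changes while the degree is constant (Proposition~\ref{prop:degree}). This is an elementary form of the quantitative uniqueness used in \cite{NV,HJ1,HKM}. Thus each point has boundedly many homogeneous models, which describe $u$ at all but boundedly many scales. One cone can avoid the nodal sets of all the models, and in the elliptic case one cone can avoid all their critical sets.

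The deviations from homogeneity are summable over the scales at every point. Together with cone splitting, this gives a modulus of continuity in time that survives a McShane extension and controls the half derivative (Proposition~\ref{prop:regular}).

For the parabolic singular set, a model such as $x_1^2+2t$ admits no transversal spatial $2$-plane. Points that spend at most $m$ scales near time-dependent models can be covered by about $2^m$ graphs (Proposition~\ref{prop:count}). The remaining points have measure about $2^{-m}$, because such models have at most $n-1$ symmetries (Proposition~\ref{prop:tail}). For Theorem~\ref{thm:smooth}, the caloric models are replaced by semialgebraic ones.

\subsection*{Notation}
A \emph{scale} is an integer power of $2$. We write $\delta_r(x,t)=(rx,r^2t)$ and $u_{\bx,r}(\bz)=u(\bx+\delta_r\bz)$. Polynomials in $(x,t)$ are graded so that $t$ has degree two. The homogeneous part of $h$ of degree $j$ is $h^j$, and $\|h\|=\max_j\|h^j\|_{L^2(P_1)}$.

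A function is \emph{$A$-caloric} if $\partial_th=\Div(A\nabla h)$. It is \emph{caloric} if this holds for some constant matrix $A$ satisfying the bounds in \eqref{eq:pde}. Homogeneous parts of caloric polynomials are caloric. A nonzero caloric polynomial does not vanish identically on any time slice. The caloric polynomials of norm one and bounded degree form a compact set.

\section{Cones and Lipschitz Graphs}

This section contains the covering lemma used in all four theorems. Here $|\cdot|$ is either the Euclidean or the parabolic norm on $\R^{n+1}$, and $\Pi\colon\R^{n+1}\to\R^{n+1}$ is a linear map with $|\Pi\bz|\le|\bz|$. Fix $\eta\in(0,1)$.

\begin{definition}
A scale $r$ is \emph{bad} for a point $\bx$ of a set $E$ if some $\by\in E$ satisfies
\begin{equation}\label{eq:cone}
\tfrac r2<|\by-\bx|\le r,\qquad|\Pi(\by-\bx)|<\eta|\by-\bx|.
\end{equation}
\end{definition}

\begin{lemma}[Covering lemma]\label{lem:cover}
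Let $E$ be bounded, and suppose that each of its points has at most $m$ bad scales. Then $E$ is the union of at most $C(n,\eta)^m$ sets, on each of which
\begin{equation}\label{eq:graph}
|\Pi(\by-\bx)|\ge\tfrac\eta2|\by-\bx|.
\end{equation}
\end{lemma}

\begin{proof}
For each scale $r$, let $\mathcal D_r$ be the coarsest partition into half-open dyadic cubes (parabolic ones, for the parabolic norm) of diameter at most $\eta r/20$. These partitions are nested. Call $R,R'\in\mathcal D_r$ \emph{partners} if there are $\bx\in E\cap R$ and $\by\in E\cap R'$ that violate \eqref{eq:graph} and satisfy $r/2<|\bx-\by|\le r$. This relation is symmetric, partners are distinct, and a cube has at most $\Delta=\Delta(n,\eta)$ partners. Call a cube \emph{marked} if it has a partner.

With $R,\bx,\by$ as above, put $l=|\bx-\by|$. Any $\bz\in E\cap R$ has $|\bz-\bx|\le\eta l/10$. Hence $0.9\,l\le|\by-\bz|\le1.1\,l$ and $|\Pi(\by-\bz)|<0.6\,\eta l$, so one of $r/2,r,2r$ is bad for $\bz$. Therefore each point of $E$ lies in at most $3m$ marked cubes.

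We give each marked cube a letter from $\{0,\dots,\Delta\}$. The \emph{word} of a point or a cube is the list of letters of the marked cubes containing it, largest first. Let $k(R)$ be the length of the word of $R$, which does not depend on the choice of letters. We treat the generations from large to small, and the marked cubes of one generation in any order. The letter of $R$ is chosen to differ from the $k(R)$-th letter of the word of each partner, whenever that letter exists and has already been assigned. At most $\Delta$ letters are forbidden.

Let $R,R'$ be partners. We may assume that $k(R)<k(R')$, or that $k(R)=k(R')$ and $R$ was treated later. In both cases the $k(R)$-th letter of the word of $R'$ was assigned before the letter of $R$. So points of $E\cap R$ and of $E\cap R'$ have different words. Thus \eqref{eq:graph} holds for any two points with the same word, and there are at most $(\Delta+2)^{3m}$ words.
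\end{proof}

If $\Pi$ is a Euclidean orthogonal projection, a set satisfying \eqref{eq:graph} lies on a $(2/\eta)$-Lipschitz graph over the range of $\Pi$, by Kirszbraun's theorem.

\section{Degree and Cone Splitting}\label{sec:degree}

We now describe $u$ at all scales around one point, and then compare two points.

\subsection{Polynomial approximation}
We use the following interior estimate for Dini coefficients \cite{DEK}. If a family of solutions of \eqref{eq:pde} on $P_4$, with the same $M$ and $\omega$, is bounded in $L^2(P_4)$, then the solutions and their spatial gradients are bounded and equicontinuous on $P_3$. Replacing $\omega(r)$ by $\omega(r)+r$, we assume that $\omega(r)\ge r$.

\begin{lemma}\label{lem:approx}
Assume \eqref{eq:pde} and \eqref{eq:doubling}, and fix an integer $D$ with $4^{D-1}\ge\Lambda$. There are $C,c$, depending only on $n,M,\omega,\Lambda,D$, with the following property. For $\bx\in P_{1/3}$ and $0<r\le c$, there is a caloric polynomial $h\ne0$ of degree at most $D$ with
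\[
\|u_{\bx,r}-h\|_{L^2(P_4)}\le C\omega(r)\|h\|.
\]
Moreover, $\|h\|^{-1}\sup_{P_3}(|u_{\bx,r}-h|+|\nabla u_{\bx,r}-\nabla h|)\to0$ as $r\to0$, uniformly in $u$ and $\bx$.
\end{lemma}

\begin{proof}
We use a Campanato iteration. Fix $\by\in P_{1/2}$ and $A=a(\by)$. Let $H(r)$ be the root mean square of $u$ on $Q(\by,r)$. Let $X(r)$ be the least root mean square of $u-h$ there, over $A$-caloric polynomials $h$ of degree at most $D$. For $r\le\Lambda^{-1}$ and a scale $\theta\le\frac12$, \eqref{eq:doubling} gives $H(r)\le\theta^{1-D}H(\theta r)$.

Let $w$ be the $A$-caloric function on $Q(\by,r)$ with the parabolic boundary values of $u$. Then
\[
\partial_t(u-w)-\Div(A\nabla(u-w))=\Div((a-A)\nabla u)+g,\qquad|g|\le M(|u|+|\nabla u|).
\]
By the energy, Poincar\'e and Caccioppoli inequalities, the root mean square of $u-w$ is at most $C\omega(r)H(2r)\le C\omega(r)H(r)$.

Let $h$ attain $X(r)$. The Taylor polynomial of $w-h$ of degree $D$ at $\by$ is $A$-caloric. On $Q(\by,\theta r)$ it differs from $w-h$ by at most $C\theta^{D+1}(X(r)+\omega(r)H(r))$. Therefore
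\[
X(\theta r)\le C\theta^{D+1}X(r)+C(\theta)\omega(r)H(r).
\]
Since $\omega(\theta r)\ge\theta\omega(r)$, the quotient $Y=X/(\omega H)$ satisfies $Y(\theta r)\le C\theta Y(r)+C(\theta)$. Fix $\theta$ with $C\theta\le\frac12$. As $Y\le1/\omega$ is bounded on $[\theta\Lambda^{-1},\Lambda^{-1}]$, it is bounded on $(0,\Lambda^{-1}]$.

Apply this with $\by=\bx+(0,16r^2)$ and radius $6r$, noting that $P(\bx,4r)\subset Q(\by,6r)$. For small $r$, the optimal polynomial has root mean square at least $H(6r)/2$. The first claim follows by rescaling and the equivalence of norms on polynomials of degree at most $D$. The second follows from the first and the equicontinuity of $u_{\bx,r}/\|h\|$ and its gradient.
\end{proof}

Let $\lambda>0$ be small. By Lemma~\ref{lem:approx}, there is $\bar r>0$ such that the following holds after replacing $u$ by $u_{\bx_0,r_0}$, for any $\bx_0\in P_{1/4}$ and $r_0\le\bar r$.

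\medskip\noindent\textbf{Convention.} For every $\bx\in P_{1/2}$ and every scale $r\le1$, a caloric polynomial $h_{\bx,r}\ne0$ of degree at most $D$ has been fixed such that
\begin{align}
\|u_{\bx,r}-h_{\bx,r}\|_{L^2(P_4)}&\le\epsilon(r)\|h_{\bx,r}\|,\label{eq:L2}\\
\sup_{P_3}\big(|u_{\bx,r}-h_{\bx,r}|+|\nabla u_{\bx,r}-\nabla h_{\bx,r}|\big)&\le\lambda\|h_{\bx,r}\|.\label{eq:C1}
\end{align}
Here $\epsilon(r)=C\omega(r_0\min\{r,1\})$, and the sum of $\epsilon(r)$ over all scales $r\le1$ is at most $\lambda$. We write $Z=Z(u)\cap P_{1/2}$ and $S=S(u)\cap P_{1/2}$.

\medskip
It suffices to work in this setting. Indeed, a ball of radius $r$ in $P_{1/4}$ is covered by boundedly many balls $P(\bx_0,r_0/2)$ with $r_0=\min\{r,\bar r\}$, and parabolic dilations preserve $L$-regular graphs. From here through Section~\ref{sec:singular}, the constants $C,c$ depend only on $n,M,D$, and further dependence is shown by a subscript. The number $\lambda$ is fixed in terms of $n,M,D$, small enough for the finitely many requirements below.

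\subsection{Monotonicity and quantitative uniqueness}
The following integer takes the place of the frequency.

\begin{definition}
The \emph{degree} $d(\bx,r)$ is the least $d$ with $\|h^d_{\bx,r}\|=\|h_{\bx,r}\|$. For this $d$, set
\[
p_{\bx,r}=h^d_{\bx,r}/\|h_{\bx,r}\|,\qquad\bar u_{\bx,r}=u_{\bx,r}/\|h_{\bx,r}\|.
\]
For $0\le j\le D+1$, let $\rho_j(\bx)$ be the largest scale $r\le1$ with $d(\bx,r)<j$, or $0$ if there is none. Finally, put
\[
\hat\epsilon(r)=\sum_{k\ge0}2^{-k}\epsilon(2^kr),\qquad
e(\bx,r)=\hat\epsilon(r)+\sum_{j=0}^{D+1}\min\Big\{\frac r{\rho_j(\bx)},\frac{\rho_j(\bx)}r\Big\},
\]
where terms with $\rho_j(\bx)=0$ are zero.
\end{definition}

The function $\hat\epsilon$ is concave, nondecreasing and at most $2\lambda$. Its sum over the scales $r\le1$ is at most $4\lambda$. Hence
\begin{equation}\label{eq:sum}
\sum_{r\le1}e(\bx,r)\le C\qquad\text{for every }\bx\in P_{1/2}.
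\end{equation}
By \eqref{eq:C1} at the origin, the degree is always at least $1$ on $Z$ and at least $2$ on $S$.

\begin{proposition}\label{prop:degree}
Let $\bx\in P_{1/2}$.
\begin{enumerate}
\item $d(\bx,r)$ is nondecreasing in $r$. Thus $d(\bx,r)=d$ exactly when $\rho_d(\bx)<r\le\rho_{d+1}(\bx)$.
\item If $d(\bx,r)=d(\bx,s)$, then $\|p_{\bx,r}-p_{\bx,s}\|\le C\lambda$.
\item $\big\|h_{\bx,r}/\|h_{\bx,r}\|-p_{\bx,r}\big\|\le Ce(\bx,r)$, and so $\|\bar u_{\bx,r}-p_{\bx,r}\|_{L^2(P_4)}\le Ce(\bx,r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop $\bx$ from the notation. By \eqref{eq:L2}, $\|h_{r/2}-h_r\circ\delta_{1/2}\|\le C\epsilon(r)(\|h_r\|+\|h_{r/2}\|)$. For small $\lambda$ this yields
\begin{equation}\label{eq:step}
\|2^jh^j_{r/2}-h^j_r\|\le C\epsilon(r)\|h_r\|\le\tfrac14\|h_r\|\qquad(0\le j\le D).
\end{equation}
Let $d=d(r)$. Then $2^d\|h^d_{r/2}\|\ge\frac34\|h_r\|$, while $2^d\|h^j_{r/2}\|\le\frac58\|h_r\|$ for $j>d$. This proves (1).

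Suppose that $d(r/2)=d$. Taking $j=d$ in \eqref{eq:step} gives $\|p_{r/2}-p_r\|\le C\epsilon(r)$, and (2) follows by summation.

Let $T(r)$ and $U(r)$ be the maxima of $\|h^j_r\|/\|h_r\|$ over $j>d$ and $j<d$, respectively, with an empty maximum equal to zero. Both are at most $1$. If $d(r/2)=d$, then \eqref{eq:step} gives
\[
T(r/2)\le\tfrac12T(r)+C\epsilon(r),\qquad U(r)\le\tfrac12U(r/2)+C\epsilon(r).
\]
Iterate the first inequality from the scale $\rho_{d+1}$ down to $r$. Iterate the second from $r$ down to $2\rho_d$, or indefinitely if $\rho_d=0$. We get $T(r)\le r/\rho_{d+1}+C\hat\epsilon(r)$ and $U(r)\le2\rho_d/r+C\epsilon(r)$, which proves (3).
\end{proof}

\begin{definition}
If $\rho_d(\bx)<\rho_{d+1}(\bx)$, the polynomial $p^d_{\bx}=p_{\bx,\rho_{d+1}(\bx)}$ is the \emph{model} of degree $d$ at $\bx$. A scale $r$ of degree $d$ is \emph{pinched} at $\bx$ if $\lambda^{-1}\rho_d(\bx)\le r\le\lambda\rho_{d+1}(\bx)$.
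\end{definition}

At each point, all but $C_\lambda$ scales $r\le1$ are pinched. At a pinched scale of degree $d$, Proposition~\ref{prop:degree} and \eqref{eq:C1} give
\begin{equation}\label{eq:pinched}
e(\bx,r)\le C\lambda,\qquad\sup_{P_3}\big(|\bar u_{\bx,r}-p^d_{\bx}|+|\nabla\bar u_{\bx,r}-\nabla p^d_{\bx}|\big)\le C\lambda.
\end{equation}

\subsection{Cone splitting}
The next lemma is the counterpart of the cone splitting inequality of \cite{HKM}.

\begin{lemma}\label{lem:split}
Let $\bx,\by\in P_{1/2}$, and let $r\in[|\bx-\by|,1]$ be a scale. Write $\bz=(z,z_0)=\delta_r^{-1}(\by-\bx)$ and $p=p_{\bx,r}$. Then
\begin{equation}\label{eq:split}
\|z\cdot\nabla p\|+|z_0|\,\|\partial_tp\|\le C\big(e(\bx,r)+e(\by,r)\big).
\end{equation}
Moreover, there is $C_0=C_0(n,M,D)\ge1$ such that for every $j$,
\begin{equation}\label{eq:rho}
\rho_j(\bx)\le C_0\big(\rho_j(\by)+|\bx-\by|\big).
\end{equation}
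\end{lemma}

\begin{proof}
Put $e=e(\bx,r)+e(\by,r)$ and $d=d(\bx,r)$. For \eqref{eq:split} we may assume that $e\le c$. We have $\bar u_{\bx,r}(\cdot+\bz)=\mu\bar u_{\by,r}$ for some $\mu>0$. Comparing both sides on $P_1$ by Proposition~\ref{prop:degree}(3), we get
\[
\|p(\cdot+\bz)-\mu p_{\by,r}\|\le Ce(1+\mu).
\]
Hence $\mu\le C$, and the right side is at most $Ce<1$. The parts of $p(\cdot+\bz)$ of degrees $d$, $d-1$ and $d-2$ are
\[
p,\qquad z\cdot\nabla p,\qquad z_0\partial_tp+\tfrac12(z\cdot\nabla)^2p.
\]
The first has norm one, so $d(\by,r)=d$. The other two therefore have norm at most $Ce$, which gives \eqref{eq:split}.

A scale with $\rho_j(\by)+|\bx-\by|<r\le\rho_j(\bx)$ has $d(\bx,r)<j\le d(\by,r)$, so $e>c$ at that scale. By \eqref{eq:sum} there are at most $C$ such scales, and \eqref{eq:rho} follows.
\end{proof}

\section{Transversal Planes}

Next we choose a cone at each point that avoids the nodal or critical sets of its models. We begin with a parabolic version of an observation of Brelot and Choquet \cite{BC}.

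\begin{lemma}\label{lem:factor}
If $p\ne0$ is a homogeneous caloric polynomial, then $p,\partial_1p,\dots,\partial_np$ have no nonconstant common factor.
\end{lemma}

\begin{proof}
After a linear change of $x$, we have $\partial_tp=\Delta p$. Let $g$ be an irreducible real common factor, which is necessarily homogeneous, and write $p=gf$. Then $g$ divides $f\partial_ig$ for all $i$. So either $g$ divides $f$, or $\nabla g=0$ and $g$ is a multiple of $t$. In both cases $p=\sigma f_1$, where $\sigma\in\{g^2,-t\}$ and $\deg f_1<\deg p$.

The polynomial $p(\cdot,-1)$ is an eigenfunction of $\Delta-\frac x2\cdot\nabla$ with eigenvalue $-\frac12\deg p$. It is therefore orthogonal in $L^2(e^{-|x|^2/4}dx)$ to all polynomials of lower degree. Thus $\int(\sigma f_1^2)(x,-1)e^{-|x|^2/4}dx=0$. This forces $p(\cdot,-1)=0$, a contradiction.
\end{proof}

For each homogeneous caloric $p$ with $\|p\|=1$ and $1\le\deg p\le D$, let $\nu(p)$ be the direction of $\nabla p$ at a point of $\overline{P_1}$ where $|\nabla p|$ is largest. This maximum is at least $c$ by compactness, so
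\begin{equation}\label{eq:nu}
|z\cdot\nu(p)|\le C\|z\cdot\nabla p\|\qquad(z\in\R^n).
\end{equation}

\begin{definition}
Let $\kappa>0$. A model $p$ is \emph{static} if $\|\partial_tp\|\le\kappa$, and \emph{moving} otherwise. A scale is called static or moving at $\bx$ according to the model of its degree.
\begin{enumerate}
\item A line $W\subset\R^n$ is \emph{adapted} to $\bx\in Z$ if $|p(w,0)|\ge\kappa$ for every unit $w\in W$ and every model $p$ at $\bx$.
\item A $2$-plane $W\subset\R^n$ is \emph{adapted} to $\bx\in S$ if $|\nabla p(w,0)|\ge\kappa$ for every unit $w\in W$ and every static model $p$ at $\bx$, and if for every model $p$ at $\bx$ the projection of $\nu(p)$ to $W$ has length at least $\kappa$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:planes}
There are $\kappa>0$ and a finite family $\mathcal W$ of subspaces, depending only on $n,M,D$, such that each point of $Z$ has an adapted line in $\mathcal W$ and, if $n\ge2$, each point of $S$ has an adapted $2$-plane in $\mathcal W$.
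\end{lemma}

\begin{proof}
We prove this for arbitrary lists of at most $D$ unit vectors and homogeneous caloric polynomials of norm one, with degrees between $1$ and $D$. It suffices to find adapted subspaces without restriction, since we can then halve $\kappa$ and take $\mathcal W$ to be a fine net.

Suppose there is no adapted subspace for a sequence of lists with $\kappa\to0$. Pass to a subsequence along which the lists converge and the set of static indices is constant. No limit polynomial vanishes identically at $t=0$, so almost every unit $w$ satisfies $p(w,0)\ne0$ for all of them.

The limits of the static polynomials are independent of time. By Euler's identity and Lemma~\ref{lem:factor}, their critical sets in $\R^n$ are algebraic cones of dimension at most $n-2$. Almost every $2$-plane meets these cones only at $0$, and is orthogonal to none of the limit vectors. By continuity, such a line or plane is adapted to all late terms of the sequence, a contradiction.
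\end{proof}

We fix this $\kappa$. Given $W$, write $x=x'+x''$ with $x'\in W^\perp$ and $x''\in W$, and put $\Pi_W(x,t)=(x',t)$.

\begin{lemma}\label{lem:empty}
The following holds for all sufficiently small $\eta=\eta(n,M,D)$. Let $W$ be adapted to $\bx$, let $r$ be pinched at $\bx$, and let $\by$ satisfy \eqref{eq:cone} with $\Pi=\Pi_W$.
\begin{enumerate}
\item If $W$ is a line, then $u(\by)\ne0$.
\item If $W$ is a $2$-plane and $r$ is static at $\bx$, then $\nabla u(\by)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\dim W$, let $p$ be the model of degree $d(\bx,r)$, and let $\bz=\delta_r^{-1}(\by-\bx)$. Then $\bz$ is within distance $\eta$ of $(z'',0)$, and $\frac14\le|z''|\le1$. By homogeneity and \eqref{eq:pinched},
\[
|\nabla^{q-1}\bar u_{\bx,r}(\bz)|\ge|\nabla^{q-1}p(z'',0)|-C\eta-C\lambda\ge4^{-D}\kappa-C\eta-C\lambda>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
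Fix $x\in E$. The function $u-u(x)$ solves \eqref{eq:pde} and has a singular point at $\bx=(x,0)$. For a time-independent solution, the proof of Lemma~\ref{lem:approx} at $\bx$ uses doubling only on balls centered at $x$. So \eqref{eq:elldoubling} gives \eqref{eq:L2} and \eqref{eq:C1} for $u-u(x)$ at $\bx$ after the rescaling, with constants independent of $x$. Proposition~\ref{prop:degree} and Lemmas~\ref{lem:planes} and~\ref{lem:empty} use these estimates at that one point only.

By \eqref{eq:C1}, each $h_{\bx,r}/\|h_{\bx,r}\|$ is within $\lambda$ of a time-independent function on $P_3$. Hence every model satisfies $\|\partial_tp\|\le C\lambda\le\kappa$, and is static.

Split the rescaled set $E\cap B(0,\frac12)$ according to an adapted plane $W\in\mathcal W$. Since $\nabla u=0$ on $E$, Lemma~\ref{lem:empty}(2) shows that no pinched scale is bad for $\Pi_W$. Each point therefore has at most $C_\lambda$ bad scales, and Lemma~\ref{lem:cover} completes the proof.
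\end{proof}

\section{Regularity of the Graphs}

We now show that the sets produced by the covering lemma extend to regular graphs.

\begin{proposition}\label{prop:regular}
Let $W$ be a line or a $2$-plane adapted to every point of a nonempty set $E$. Suppose that \eqref{eq:graph} holds on $E$ with $\Pi=\Pi_W$. Then $E$ lies in a $C$-regular graph over $V=W^\perp\times\R$.
\end{proposition}

\begin{proof}
\emph{Step 1: a modulus of continuity in time.} For $\tau,\sigma\ge0$, put $G(\tau,\sigma)=\min\{\tau/\sigma,\sigma\}$, with $G(\tau,0)=0$. This function is $1$-Lipschitz in $\sigma$, and nondecreasing and subadditive in $\tau$. Also $G(\tau,\sigma)\le\sqrt\tau$ and $\int_0^\infty G(\tau,\sigma)\tau^{-3/2}d\tau\le4$.

Put $\psi(\tau)=s^2+s\hat\epsilon(s)$, where $s=\min\{\sqrt\tau,1\}$. Then $\psi$ is nondecreasing and $\psi(\tau)/\tau$ is nonincreasing, so $\psi$ is subadditive. For $\bv=(v,t)\in V$, define
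\[
\sigma_j(\bv)=\inf_{\by=(y,s)\in E}\big(\rho_j(\by)^2+|v-y'|^2+|t-s|\big)^{1/2},\qquad
\Omega(\bv,\tau)=\psi(\tau)+\sum_jG(\tau,\sigma_j(\bv)).
\]
For every $\bv$,
\begin{equation}\label{eq:Omega}
\Omega(\bv,\tau)\le C\sqrt\tau,\qquad\int_0^\infty\Omega(\bv,\tau)\,\tau^{-3/2}\,d\tau\le C.
\end{equation}
By \eqref{eq:rho} and \eqref{eq:graph}, $\sigma_j(\Pi_W\bx)\le\rho_j(\bx)\le C\sigma_j(\Pi_W\bx)$ for $\bx\in E$.

The function $\sigma_j$ is $1$-Lipschitz in $v$, and $\sigma_j^2$ is $1$-Lipschitz in $t$. So if $\bv$ and $\tilde\bv$ differ only by a time shift of size $\tau$, then
\begin{equation}\label{eq:sigma}
|\sigma_j(\bv)-\sigma_j(\tilde\bv)|\le G\big(\tau,\max\{\sigma_j(\bv),\sigma_j(\tilde\bv)\}\big).
\end{equation}

\emph{Step 2: the estimate on $E$.} Let $\bx=(x,t)$ and $\by=(y,s)$ be in $E$, and let $\tau=|t-s|$. We claim that
\begin{equation}\label{eq:onE}
|x''-y''|\le C\big(|x'-y'|+\Omega(\Pi_W\bx,\tau)+\Omega(\Pi_W\by,\tau)\big).
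\end{equation}
If $\sqrt\tau\le|x'-y'|$, this follows from \eqref{eq:graph}. Otherwise, the least scale $r\ge|\bx-\by|$ satisfies $\sqrt\tau\le r\le C\sqrt\tau$. Let $\bz$ and $p$ be as in Lemma~\ref{lem:split}, let $e=e(\bx,r)+e(\by,r)$, and let $p_*$ be the model of degree $d=d(\bx,r)$. Recall that $\|p-p_*\|\le C\lambda$. Put $q=\dim W$.

Suppose first that $q=1$ or that $p_*$ is static. For unit $w\in W$, Euler's identity gives
\[
\nabla^{q-1}(w\cdot\nabla p_*)(w,0)=(d-q+1)\nabla^{q-1}p_*(w,0),
\]
and $d\ge q$. Hence $\|w\cdot\nabla p\|\ge c$, and \eqref{eq:split} gives $|z''|\le C(|z'|+e)$.

If instead $q=2$ and $p_*$ is moving, then $|z_0|\,\|\partial_tp\|\ge c$. So $e\ge c$ by \eqref{eq:split}, and the same inequality holds because $|z''|\le1$.

Finally,
\[
re(\bx,r)=r\hat\epsilon(r)+\sum_jG(r^2,\rho_j(\bx))\le C\Omega(\Pi_W\bx,\tau),
\]
and likewise at $\by$. This proves \eqref{eq:onE}.

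\emph{Step 3: extension.} For $\bw=(w,s)\in\Pi_WE$ and $\bv=(v,t)\in V$, set
\[
\Phi_{\bw}(\bv)=|v-w|+\Omega(\bv,|t-s|)+\sum_j|\sigma_j(\bv)-\sigma_j(\bw)|.
\]
Each $\Phi=\Phi_{\bw}$ is $C$-Lipschitz in $v$. By subadditivity and \eqref{eq:sigma}, it also satisfies
\begin{equation}\label{eq:time}
|\Phi(\bv)-\Phi(\tilde\bv)|\le C\big(\Omega(\bv,\tau)+\Omega(\tilde\bv,\tau)\big)
\end{equation}
for time shifts of size $\tau$. The right side does not depend on $\bw$.

Let $f$ be a component of the map $\Pi_W\bx\mapsto x''$ on $\Pi_WE$. Since $G$ is $1$-Lipschitz in $\sigma$, \eqref{eq:onE} gives $|f(\bv)-f(\bw)|\le C_1\Phi_{\bw}(\bv)$ on $\Pi_WE$. Also $\Phi_{\bw}(\bw)=0$. Hence $\inf_{\bw}(f(\bw)+C_1\Phi_{\bw})$ extends $f$, is $C$-Lipschitz in $v$, and satisfies \eqref{eq:time}.

These properties survive truncation between $\pm\chi$, where $\chi\ge0$ is a fixed smooth compactly supported function equal to $1$ on $P_1$. We obtain a compactly supported $F\colon V\to W$ that satisfies \eqref{eq:time} and whose graph contains $E$. By \eqref{eq:Omega}, it is $C$-Lipschitz for the parabolic distance.

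\emph{Step 4: the half derivative.} Let $B\subset V$ be a parabolic ball of radius $R$. By \eqref{eq:time}, Fubini's theorem and \eqref{eq:Omega},
\[
\int_B\int_{|\tau|\le R^2}\frac{|F(v,t+\tau)-F(v,t)|}{|\tau|^{3/2}}\,d\tau\,d\bv
\le C\int_{2B}\int_0^\infty\frac{\Omega(\bv,\tau)}{\tau^{3/2}}\,d\tau\,d\bv\le C|B|.
\]
The part of $\partial_t^{1/2}F$ coming from $|\tau|>R^2$ converges because $F$ is bounded. By the Lipschitz bound, its oscillation on $B$ is at most $CR\int_{R^2}^\infty\tau^{-3/2}d\tau\le C$. So $\partial_t^{1/2}F$ is locally integrable, with mean oscillation at most $C$ on $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nodal}]
Split $Z$ according to an adapted line $W\in\mathcal W$. By Lemma~\ref{lem:empty}(1), no pinched scale is bad for $\Pi_W$. Apply Lemma~\ref{lem:cover} with $m=C_\lambda$, and then apply Proposition~\ref{prop:regular} to each resulting set.
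\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:UR}]
The upper bound follows from Theorem~\ref{thm:nodal}. For the lower bound, it suffices by pigeonholing and rescaling to show that $\HP^{n+1}(Z(u)\cap Q(\bo,1))\ge c$ when $\bo\in Z$.

By \eqref{eq:C1}, $\bar u_{\bo,1}$ is within $2\lambda$ of a caloric polynomial $h$ with $\|h\|=1$ and $h(\bo)=0$. Consider the set of times in $(-\frac14,0)$ at which $h$ is somewhere positive on $B(0,\frac12)$, and the set of times at which it is somewhere negative there. These open sets cover the interval, and both are nonempty by the strong maximum principle. Hence they intersect.

By compactness, there are points $\by^\pm$ on a common time slice with $\pm h\ge c$ on $P(\by^\pm,c)\subset Q(\bo,1)$. For each $\bz\in P_c$, the segment from $\by^-+\bz$ to $\by^++\bz$ then meets $Z(u)$. Projecting along these segments gives the bound.
\end{proof}

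\section{The Parabolic Singular Set}\label{sec:singular}

This section proves Theorem~\ref{thm:singular}. For $\bx\in S$ and a scale $R\le1$, let $\ell(\bx,R)\in[0,\infty]$ be the number of scales $r\le R$ that are moving at $\bx$. Fix an integer $J$ with $2^J\ge4C_0$.

We will use one observation twice. Let $r$ be moving and of degree $d$ at $\bx=(x,t)$. Suppose that $r$ is pinched at both $\bx$ and $\by=(y,s)$, and that $|\bx-\by|\le r$. Then \eqref{eq:split}, \eqref{eq:pinched}, \eqref{eq:nu} and Proposition~\ref{prop:degree}(2) give
\begin{equation}\label{eq:horizontal}
|(y-x)\cdot\nu(p^d_{\bx})|\le C\lambda r,\qquad|s-t|\le C\lambda r^2.
\end{equation}

\subsection{Points with few moving scales}
We label these points in such a way that their moving scales are no longer bad.

\begin{proposition}\label{prop:count}
For each integer $m\ge0$, the set $\{\bx\in S:\ell(\bx,1)\le m\}$ is contained in at most $C_\lambda(1+m)^D2^m$ $C$-regular graphs of codimension two.
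\end{proposition}

\begin{proof}
For each such $\bx$, record an adapted plane $W\in\mathcal W$ and the degrees of the moving models. For each of these degrees $d$, record also:
\begin{enumerate}
\item the number $\ell_d$ of scales of degree $d$, so that $\rho_d(\bx)=2^{-\ell_d}\rho_{d+1}(\bx)$;
\item the residue of $\log_2\rho_{d+1}(\bx)$ modulo $J$;
\item a vector $\xi_d$ from a fixed orthonormal basis of $W$ such that $|w\cdot\xi_d|+|w\cdot\nu(p^d_{\bx})|\ge c|w|$ on $W$, which exists because $W$ is adapted;
\item the residue of $\lfloor x\cdot\xi_d/\rho_d(\bx)\rfloor$ modulo $2^{\ell_d}$.
\end{enumerate}
Since $\sum_d\ell_d\le m$, there are at most $C(1+m)^D2^m$ possible records. Let $E$ be the set of points with a given record. By Lemma~\ref{lem:cover} and Proposition~\ref{prop:regular}, it suffices to show that a scale $r$ pinched at $\bx\in E$ is not bad for $\Pi_W$ in $E$. For static $r$ this is Lemma~\ref{lem:empty}(2).

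Let $r$ be moving of degree $d$, and let $\by\in E$ satisfy $r/2<|\bx-\by|\le r$. As $r\le\lambda\rho_{d+1}(\bx)$, \eqref{eq:rho} shows that $\rho_{d+1}(\bx)$ and $\rho_{d+1}(\by)$ differ by a factor of at most $2C_0$. They are equal by (2). By (1), also $\rho_d(\bx)=\rho_d(\by)=:\rho_d$. In particular, $r$ is pinched at $\by$.

The integers in (4) for $\bx$ and $\by$ differ by at most $r/\rho_d+1\le2\lambda2^{\ell_d}<2^{\ell_d}$, so they are equal. Thus $|(x-y)\cdot\xi_d|\le\rho_d\le\lambda r$. Together with (3) and \eqref{eq:horizontal}, this gives $|x''-y''|\le C(\lambda r+|x'-y'|)$. For small $\lambda$ and $\eta$, this excludes \eqref{eq:cone}.
\end{proof}

\subsection{Points with many moving scales}
By \eqref{eq:horizontal}, a long run of moving scales confines points to a set of dimension $n-1$. This gain of one dimension gives the following estimate, in which $\HP^n$ is used as an outer measure.

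\begin{proposition}\label{prop:tail}
For $\gamma\in(0,1)$ and $m\ge0$, we have $\HP^n(\{\bx\in S:\ell(\bx,1)\ge m\})\le C_{\lambda,\gamma}2^{-\gamma m}$.
\end{proposition}

\begin{proof}
We prove the following by induction on $d=1,\dots,D$. Let $R\le1$ be a scale, and let $F\subset S$ have diameter at most $R$, with $\rho_{d+1}\ge R$ on $F$. Then
\begin{equation}\label{eq:induction}
\HP^n(\{\bx\in F:\ell(\bx,R)\ge m\})\le C_{\lambda,\gamma}2^{-\gamma m}R^n\qquad\text{for all }m\in\R.
\end{equation}
For $d=1$ the set $F$ is empty, since $\rho_2=0$ on $S$. The case $d=D$, $R=1$, $F=S$ is the proposition.

Let $d\ge2$ and put $s(\bx)=\min\{\rho_d(\bx),R\}$. This function also satisfies \eqref{eq:rho}. At $\bx\in F$, all scales in $(s(\bx),R]$ have degree $d$. Splitting $F$ in two, we may assume that these scales are static at every point of $F$, or moving at every point of $F$.

Let $F_\sigma=\{\bx\in F:s(\bx)=\sigma\}$. For each scale $\sigma\le R$, let $Y_\sigma$ be a maximal $\sigma$-separated subset of $F_\sigma$. Then $F_\sigma$ is a union of at most $C\,\#Y_\sigma$ sets of diameter at most $\sigma$, and $\rho_d\ge\sigma$ on $F_\sigma$. The induction hypothesis gives
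\begin{equation}\label{eq:level}
\HP^n(\{\bx\in F_\sigma:\ell(\bx,\sigma)\ge m\})\le C_{\lambda,\gamma}2^{-\gamma m}\sigma^n\,\#Y_\sigma\qquad\text{for all }m\in\R.
\end{equation}

\emph{The static case.} Split $F_0$ according to an adapted plane $W$. Split $\bigcup_{\sigma>0}Y_\sigma$ according to $W$ and to the residue of $\log_2\sigma$ modulo $J$. By \eqref{eq:rho} and the separation of each $Y_\sigma$, distinct points of one class satisfy
\[
|\bx-\by|\ge\max\{s(\bx),s(\by)\}/(2C_0).
\]
So within its class, $\bx$ has at most $C$ bad scales $r\le s(\bx)$. By Lemma~\ref{lem:empty}(2), it has at most $C_\lambda$ bad scales in $(s(\bx),R]$, and it has none above $R$.

Lemma~\ref{lem:cover} splits each class into $C_\lambda$ sets on which $\Pi_W$ is bi-Lipschitz. For each such set, the balls of radius $cs(\bx)$ around the points $\Pi_W\bx$ are disjoint. They lie in a ball of radius $CR$ in $W^\perp\times\R$, which has parabolic dimension $n$. Hence
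\[
\HP^n(F_0)+\sum_{\sigma>0}\sigma^n\,\#Y_\sigma\le C_\lambda R^n.
\]
Here $\ell(\cdot,R)=\ell(\cdot,\sigma)$ on $F_\sigma$, and $\ell(\cdot,R)=0$ on $F_0$. Summing \eqref{eq:level} gives \eqref{eq:induction}.

\emph{The moving case.} Let $\sigma\le R$ be a scale. We claim that every $\sigma$-separated subset $Y$ of $\{\bx\in F:s(\bx)\le\sigma\}$ satisfies
\begin{equation}\label{eq:net}
\#Y\le C_\lambda(R/\sigma)^{n-1}.
\end{equation}
This is clear if $\sigma=R$. Otherwise, split $Y$ according to a coordinate vector $e_i$ with $|e_i\cdot\nu(p^d_{\bx})|\ge n^{-1/2}$, and let $\Pi(x,t)=(x-x_ie_i,0)$. The scales in $[\lambda^{-1}\sigma,\lambda R]$ are pinched at every point of $Y$. By \eqref{eq:horizontal}, none of them is bad for $\Pi$ when $\lambda$ and $\eta$ are small. There are no bad scales outside $[\sigma,R]$. So Lemma~\ref{lem:cover} splits $Y$ into $C_\lambda$ sets that admit $C$-bi-Lipschitz embeddings in $\R^{n-1}$, which proves \eqref{eq:net}.

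Letting $\sigma\to0$ in \eqref{eq:net} shows that $\HP^n(F_0)=0$. On $F_\sigma$ we have $\ell(\cdot,R)=\ell(\cdot,\sigma)+\log_2(R/\sigma)$. By \eqref{eq:level} and \eqref{eq:net}, the left side of \eqref{eq:induction} is at most
\[
C_{\lambda,\gamma}2^{-\gamma m}\sum_{0<\sigma\le R}\Big(\frac R\sigma\Big)^{\gamma+n-1}\sigma^n
=C_{\lambda,\gamma}2^{-\gamma m}R^n\sum_{0<\sigma\le R}\Big(\frac\sigma R\Big)^{1-\gamma}.
\]
The last sum is bounded because $\gamma<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Fix $\gamma'\in(\gamma,1)$, and undo the rescaling of Section~\ref{sec:degree}. By Propositions~\ref{prop:count} and~\ref{prop:tail}, for each $m\ge0$ there are at most $C(1+m)^D2^m$ $L$-regular graphs that cover $S(u)\cap P(\bx,r)$ up to measure $C_{\gamma'}2^{-\gamma'm}r^n$. Take the largest $m$ for which this number is at most $K$. Then $2^{-\gamma'm}\le C_\gamma K^{-\gamma}$. If there is no such $m$, then $K$ is bounded, and the case $m=0$ of Proposition~\ref{prop:tail} suffices. The failure for $\gamma>1$ is Example~\ref{ex:slant}.
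\end{proof}

\section{Smooth Coefficients}

We finally prove Theorem~\ref{thm:smooth}, using Lemma~\ref{lem:cover} with the Euclidean norm. As in the elliptic measure estimates of \cite{HHL,HHHN}, smoothness is used through finite multiplicity on a generic $2$-plane. We use the Tarski--Seidenberg theorem and the dimension theory of semialgebraic sets as in \cite{BCR}.

\begin{lemma}\label{lem:roots}
For $l=1,2$, let $R_l(z_l;y)$ be a monic real polynomial of degree $\mu$ in $z_l$. Suppose that its coefficients have $C^{2\mu}$ norm at most $B$ on a ball $U\subset\R^k$ of radius at most $1$. Then
\[
E=\{(z_1,z_2,y)\in\R^2\times U:R_1(z_1;y)=R_2(z_2;y)=0\}
\]
lies in $N$ $L$-Lipschitz graphs of dimension $k$, where $N$ and $L$ depend only on $k,\mu,B$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $k,\mu,B$. The case $k=0$ is trivial. The set $E$ has diameter at most $C$. Fix a point of $E$ and translate it to the origin.

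Let $\tilde R_l$ be obtained from $R_l$ by replacing each coefficient by its Taylor polynomial of degree $2\mu-1$ at $y=0$. For $(z,y)\in E$ we have $|\tilde R_l(z_l;y)|\le C|y|^{2\mu}$, so $z_l$ is within $C|y|^2$ of a complex root of $\tilde R_l(\cdot\,;y)$. Hence each $\zeta\in E$ is within $C|\zeta|^2$ of
\[
X=\{(\operatorname{Re}w_1,\operatorname{Re}w_2,y):y\in\R^k,\ w_l\in\mathbb C,\ \tilde R_l(w_l;y)=0\text{ for }l=1,2\}.
\]
This is a semialgebraic set of dimension $k$ and bounded complexity.

For a $k\times2$ matrix $A$, let $W_A=\{(z,Az):z\in\R^2\}$. The set $\{(z,A):z\ne0,\ (z,Az)\in X\}$ maps to $X$ with fibers of dimension at most $k$, so it has dimension at most $2k$. Its image under $(z,A)\mapsto(|z|,A)$ is therefore a semialgebraic subset of $\R^{2k+1}$ with empty interior and bounded complexity. Such a set lies in the zero set of the product of the nonzero polynomials in a quantifier-free description. So the image lies in the zero set of a nonzero polynomial $\sum_jq_j(A)s^j$ of bounded degree.

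Fix a norm on polynomials in $A$ of this degree. By compactness, there is $A_0$ in a fixed finite set such that
\[
c\|q_j\|\le|q_j(A)|\le C\|q_j\|\qquad\text{for all }j\text{ whenever }|A-A_0|\le c.
\]
For such $A$, at a root $s>0$ the largest term of $\sum_jq_j(A)s^j$ is comparable to another term. So $s$ is comparable to one of the numbers $(\|q_i\|/\|q_j\|)^{1/(j-i)}$, where $i\ne j$ and $q_i,q_j\ne0$.

Any vector $(z,y)$ making a small angle with $W_{A_0}$ has length comparable to $|z|$. It lies on $W_A$ for $A=A_0+(y-A_0z)z^T/|z|^2$, and $|A-A_0|\le c$. Thus $X$ meets a cone of fixed aperture around $W_{A_0}$ at no more than $C$ scales. By the approximation above, the same is true of $E\cap B(0,c)$ with half the aperture. It is then true of $E$, whose diameter is bounded. Split $E$ according to $A_0$, and apply Lemma~\ref{lem:cover} with $\Pi$ the orthogonal projection onto $W_{A_0}^\perp$.
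\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
An invertible linear map sends a Lipschitz graph into a Lipschitz graph with controlled constant. So we may rescale by $\bar r$ as in Section~\ref{sec:degree}, normalize $\|h_{\bo,1}\|=1$, and cover $S(u)\cap\overline{P_{1/4}}$. It suffices to show that every sequence $u_j$ of such solutions has a subsequence along which the covers have bounded $N$ and $L$.

By interior estimates, we may assume that the coefficients converge smoothly on $P_2$, and that $\|u_j-u_\infty\|_{C^j(P_2)}\le2^{-j^2}$ for a solution $u_\infty$ of the limit equation. Take $\phi\in C_c^\infty((\frac34,\frac32))$ with $\phi(1)=1$, and set
\[
U(\bx,s)=u_\infty(\bx)+\sum_j\phi(2^js)\big(u_j(\bx)-u_\infty(\bx)\big).
\]
Then $U$ is smooth, $U(\cdot,0)=u_\infty$ and $U(\cdot,2^{-j})=u_j$.

Fix $\bx_*\in\overline{P_{1/4}}$. By compactness, it suffices to cover $S(u_j)$ uniformly for large $j$ in some fixed neighborhood of $\bx_*$. We may assume that $\bx_*\in S(u_\infty)$.

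By \eqref{eq:C1} and \eqref{eq:step}, each $u_j$ satisfies $\|h_{\bx_*,1}\|\ge c$ and $\|h_{\bx_*,r/2}\|\ge2^{-D-1}\|h_{\bx_*,r}\|$. Hence $\sup_{P(\bx_*,r)}|u_\infty|\ge cr^{D+1}$, and the Taylor series $\hat u$ of $u_\infty$ at $\bx_*$ is nonzero. Its part $p$ of lowest parabolic degree is caloric.

Consider the ideal $\hat I=(\hat u,\partial_1\hat u,\dots,\partial_n\hat u)$ in the unique factorization domain $\R[[x,t]]$. If $\hat I$ had height one, its generators would have a common factor that is not a unit. The lowest-degree part of that factor would divide $p$ and every $\partial_ip$, contradicting Lemma~\ref{lem:factor}. So $\R[[x,t]]/\hat I$ has dimension at most $n-1$.

A generic linear form lowers this dimension as long as it is positive. So there are orthogonal coordinates $(z,y)\in\R^2\times\R^{n-1}$ centered at $\bx_*$ such that $\hat I+(y)$ contains a power of the maximal ideal.

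Let $\mathcal E$ be the ring of smooth germs in $(z,y,s)$ at the origin. Let $I\subset\mathcal E$ be generated by $U,\partial_{x_1}U,\dots,\partial_{x_n}U$. By Nakayama's lemma, $I+(y,s)$ also contains a power of the maximal ideal, so it has finite codimension.

The Malgrange preparation theorem \cite[Chapter IV, Theorem 3.6]{GG} states that a finitely generated $\mathcal E$-module $\mathcal M$ with $\dim_\R\mathcal M/(y,s)\mathcal M<\infty$ is finitely generated over the smooth germs in $(y,s)$. Apply it to $\mathcal E/I$. The Cayley--Hamilton theorem then gives monic polynomials $R_l(z_l;y,s)\in I$ for $l=1,2$, of a common degree and with smooth coefficients.

In a fixed neighborhood of $\bx_*$, and for large $j$, both $R_1(z_1;y,2^{-j})$ and $R_2(z_2;y,2^{-j})$ vanish on $S(u_j)$. Lemma~\ref{lem:roots} with $k=n-1$ gives a cover with constants independent of $j$.
\end{proof}

\appendix
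\section{Examples}

The following examples show the limits of the main theorems. Each has Lipschitz leading coefficients and $\Theta<\infty$.

\begin{example}[The graphs cannot be $C^1$]\label{ex:C1}
Let $g(s)=\varepsilon e^{-1/s^2}\sin(1/s)$ with $\varepsilon$ small. On $\R^3$, the function $u=x_1(x_1^2-3x_2^2+3g(x_3))$ solves the smooth divergence form equation
\[
\big(1-\tfrac12g''(x_3)\big)\partial_1^2u+\partial_2^2u+\partial_3^2u=0,
\]
and $S(u)=\{x_1=0,\ x_2^2=g(x_3)\}$. Near each point $q_k=(0,0,1/(k\pi))$, this set is a smooth curve, tangent to $e_2$ at $q_k$.

Suppose that finitely many Lipschitz graphs of dimension one cover $S(u)$ near $0$. For infinitely many $k$, one and the same graph contains points of $S(u)\setminus\{q_k\}$ tending to $q_k$, and hence contains $q_k$. Arbitrarily near $0$, this graph has secants in the direction $e_3$ and secants with directions tending to $e_2$. So it is not $C^1$, and its Lipschitz constant is at least $1$.
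\end{example}

\begin{example}[The exponent in Theorem~\ref{thm:singular}]\label{ex:slant}
Let $n=2$. The function $u=x_1(x_1^2+6t-6g(x_2))$ solves
\[
\partial_tu=(1+g''(x_2))\partial_1^2u+\partial_2^2u,\qquad S(u)=\{x_1=0,\ t=g(x_2)\}.
\]
For $g(s)=\varepsilon s$ with $0<\varepsilon\le\frac14$, this is the heat equation, and $\Theta$ is bounded independently of $\varepsilon$. The set $S(u)$ is then a slanted line, of the kind discussed in \cite{Ko}. On it, $\HP^2$ is a constant multiple of Lebesgue measure in $t$.

The part of the line in $P_{1/4}$ has duration $\varepsilon/2$. Two of its points that lie on one $L$-regular graph of codimension two satisfy $|t-s|/\varepsilon\le L|t-s|^{1/2}$, so $|t-s|\le L^2\varepsilon^2$. Take $L\ge1$ and $\varepsilon=1/(4KL^2)$. Then any $K$ such graphs miss a set of measure at least $c/(KL^2)$.

For $g(s)=\varepsilon^3\sin(s/\varepsilon)$, the constants $M$ and $\Theta$ again stay bounded. Now $S(u)\cap P_{1/4}$ has at least $c/\varepsilon$ points on every slice with $|t|<\varepsilon^3$, for small $\varepsilon$. So no bounded number of graphs over the time axis can cover it, whatever their regularity. This also shows that the bound for almost every time slice of $S(u)$ stated in \cite[Section 1.2]{HKM} for Lipschitz coefficients is not uniform in $t$. It remains true after integration in time.
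\end{example}

\begin{example}[Theorem~\ref{thm:smooth} fails for a bounded drift]\label{ex:weierstrass}
Let $\chi\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$, and put $V(y,t)=\chi(y)\operatorname{Re}\big(e^{it}\sinh(\sqrt i\,y)/\sqrt i\big)$. Then $(\partial_t-\partial_y^2)V$ is bounded and supported in $1\le|y|\le2$. For $n=2$, define
\[
u=x_1x_2-\sum_{k\ge2}8^{-k}V(2^kx_2,4^kt).
\]
Termwise differentiation gives $|\partial_tu-\Delta u|\le C|x_2|=C|\partial_1u|$, and
\[
S(u)=\Big\{x_2=0,\ x_1=\sum_{k\ge2}4^{-k}\cos(4^kt)\Big\}.
\]
By Hardy's theorem \cite{Har}, the last series has a finite derivative nowhere. Hence every arc of $S(u)$ has infinite Euclidean length.
\end{example}

\end{document}
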